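\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbf C}
\newcommand{\R}{\mathbf R}
\newcommand{\Z}{\mathbf Z}
\newcommand{\HH}{\mathbf H}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\Ws}{W^s_{\mathrm{loc}}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\pr}{pr}

\begin{document}

\title[Anosov flows and solenoids]{Anosov flows and solenoids as exceptional minimal sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider a transitive Anosov flow on a closed $3$-manifold, with orientable invariant bundles. We prove that its weak unstable foliation is an exceptional minimal set of a degree two holomorphic foliation of some complex projective space, and of every nearby foliation. The same holds for the suspension of a suitable power of any mixing hyperbolic attractor with oriented one-dimensional unstable manifolds. We deduce that Sullivan's solenoid is an exceptional minimal set of a foliation of a projective manifold.
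\end{abstract}

\maketitle

\section{Introduction}

Which laminations are minimal sets of algebraic differential equations? An \emph{exceptional minimal set} of a singular holomorphic foliation by curves is a nonempty proper compact union of leaves that avoids the singular points, in which every leaf is dense, and which is not a compact curve. Camacho, Lins Neto and Sad \cite{CLS} asked whether there are any in $\C P^2$. This question led Deroin \cite{D1} to embed variants of Sullivan's solenoid \cite{Su} in the plane with $\varepsilon$-holomorphic leaves.

In projective spaces of higher dimension, many abstract laminations can be embedded with holomorphic leaves \cite{Gh,OS,D2,FSW}. These constructions provide no differential equation for the leaves. In the introduction of \cite{D2}, Deroin describes the goal behind them: to realize the laminations coming from iteration, tilings or arithmetic as limit sets of holomorphic foliations of projective manifolds, and so to go beyond Riccati equations and their relatives. One cannot get there by approximating the tangent lines with polynomial vector fields of increasing degree. Away from its singularities, a foliation of degree $d$ has cotangent bundle $\mathcal O(d-1)$, so the embedding already constrains the degree.

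We solve this realization problem for two large classes of laminations. The first result is that \emph{the weak unstable foliation of every transitive Anosov flow on a closed $3$-manifold, with orientable stable and unstable bundles, is homeomorphic to an exceptional minimal set of every foliation in a nonempty open set of degree two foliations of some $\C P^N$} (Theorem~\ref{anosov}). The orientation hypothesis always holds on a cover of degree at most four.

As far as we know, the only Anosov flows previously realized in projective manifolds are algebraic ones: geodesic flows, through Riccati equations, and suspensions, near the cusps of Hilbert modular surfaces (see \cite{DD}). The theorem also covers the flows of Handel and Thurston on graph manifolds \cite{HT}, those of Goodman on hyperbolic manifolds \cite{Go}, and flows such as that of Bonatti and Langevin \cite{BL}, whose leaf space in the universal cover is not Hausdorff.

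The second result is that \emph{the suspension of any mixing hyperbolic attractor with oriented one-dimensional unstable manifolds is an exceptional minimal set of a foliation of a projective manifold, and a finite cyclic cover of it is one for an open set of degree two foliations of some $\C P^N$} (Theorem~\ref{suspension}). This applies to Sullivan's solenoid and to the oriented solenoids of Williams \cite{Wi}.

\section{Structure of the proof}

In Section~\ref{attractors} we describe the leaves of an attractor as orbits of the affine group. We then magnify the transverse direction. If the attractor has a suitable transverse coordinate and no short periodic orbit, the result looks, on very large balls, like a solvable Lie group $S$. The group depends only on the type of the coordinate.

In Section~\ref{model} we construct an $S$-invariant quadratic differential equation on $L^1(S)$, with an explicit solution parametrized by the upper half-plane. The main point (Proposition~\ref{stability}) is that, up to a change of time, this solution attracts its neighbours as time approaches the real axis. This stability is proved once, independently of the attractor.

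In Section~\ref{discrete} we copy the equation onto a fine net near the attractor. This gives a quadratic vector field in finitely many variables, for which the leaves are approximate solutions. In Section~\ref{shadowing} we correct them to true solutions and show that the lamination is embedded. Section~\ref{examples} checks the hypotheses for Anosov flows and for suspensions. For Anosov flows, the short periodic orbits are removed by a time change.

Several ingredients come from elsewhere. We use the measures of Margulis \cite{Mg}, Calder\'on's reproducing formula in the manner of \cite{FG}, the invariant section method \cite{HPS}, and Assouad's embedding trick \cite{As}. The condition in Lemma~\ref{mellin} is familiar from fragmentation processes \cite{JN}. The idea of designing a quadratic equation so that it carries out a prescribed cascade appears in Tao's work on fluid equations \cite{Ta}.

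\section{Attractors and the affine group}\label{attractors}

\subsection{Transverse coordinates}
Let $G$ be the group of maps $\tau\mapsto x+y\tau$ of the upper half-plane $\HH$, with $x\in\R$ and $y>0$. We write its elements $(x,y)$, and put $a_t=(0,e^{-t})$.

By an \emph{attractor} we mean a compact transitive hyperbolic set $K$ of a smooth nonsingular flow $\varphi_t$, whose strong unstable manifolds are one-dimensional and contained in $K$. It has a local product structure. Its weak unstable manifolds form a lamination by surfaces, all of whose leaves are dense and noncompact. We write $\Ws(p)$ for the intersection of $K$ with a closed local strong stable manifold of $p$, of small fixed size.

The attractor is \emph{normalized} if its strong unstable manifolds are the orbits of a continuous flow $h_x$ such that $\varphi_th_x=h_{e^tx}\varphi_t$. In that case
\[ p\cdot(x,y)=\varphi_{-\log y}(h_xp) \]
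is a right action of $G$ whose orbits are the leaves. No nontrivial translation fixes a point. If $(x,y)$ fixes a point and $y\ne1$, then $|\log y|$ is a multiple of the period of a closed orbit. Hence, if all periods exceed $2r$, the map $g\mapsto p\cdot g$ is injective on $\{|\log y|\le r\}$.

Let $g$ range over a compact subset of $G$, and let $p'\in\Ws(p)$ be close to $p$. There is a unique $g'$ close to $g$ with $p'\cdot g'\in\Ws(p\cdot g)$, and $g'\to g$ uniformly as $p'\to p$. This is the holonomy of the lamination.

\begin{definition}\label{coordinate}
Let $m\ge1$ and $\gamma>0$. A \emph{transverse coordinate of type $(m,\gamma)$} is a continuous function $\zeta(p,p')\in\R^m$, defined for $p'\in\Ws(p)$, such that:

(i) $\zeta(p,p')+\zeta(p',p'')=\zeta(p,p'')$ whenever all three are defined, and $\zeta(p,p')\neq0$ if $p\ne p'$;

(ii) for $g=(x,y)$ and $g'$ as above,
\[ \zeta(p\cdot g,p'\cdot g')=y^\gamma\zeta(p,p')+o(|\zeta(p,p')|)\quad\text{as }p'\to p, \]
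uniformly in $p\in K$ and in $g$ on compact sets.
\end{definition}

A homogeneous quadratic vector field on $\C^{N+1}$ induces a foliation by curves of $\C P^N$, of degree two if the field is generic. We say that a foliation \emph{realizes} $K$ if there is a homeomorphism from $K$ to an exceptional minimal set that sends each leaf onto a leaf. Sections~\ref{model} to~\ref{shadowing} prove the following statement.

\begin{theorem}\label{main}
For every $(m,\gamma)$ there is a number $\Pi(m,\gamma)$ with the following property. Let $K$ be a normalized attractor with a transverse coordinate of type $(m,\gamma)$, all of whose periods exceed $\Pi(m,\gamma)$. Then, for some $N$, there is a nonempty open set of homogeneous quadratic vector fields on $\C^{N+1}$ whose foliations realize $K$.

Suppose moreover that a finite group acts freely on $K$, commutes with $G$, and transforms $\zeta$ by an orthogonal representation. Then it acts linearly on $\C^{N+1}$ in such a way that one of these fields is invariant and the corresponding embedding of $K$ is equivariant.
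\end{theorem}

\subsection{Relative positions}
Fix $(m,\gamma)$. Let $S$ be the group of transformations
\[ (\tau,w)\longmapsto(x+y\tau,\ z+y^{-\gamma}w) \]
of $\HH\times\R^m$. It contains $G$ and $\R^m$. Each element is uniquely a product $gz$ with $g\in G$ and $z\in\R^m$, and $zg=g\,(y^\gamma z)$. We give $S$ the left-invariant metric $y^{-2}(dx^2+dy^2)+y^{2\gamma}|dz|^2$. We write $dg$ for its volume and $B(r)$ for the closed ball of radius $r$ about the identity. The group $O(m)$ acts on $S$ by isometric automorphisms. All auxiliary functions on $S$ will be chosen $O(m)$-invariant.

Let $\delta>0$. We say that $gz\in S$ is a \emph{position of $p'$ relative to $p$} if
\[ p'\in\Ws(p\cdot g)\quad\text{and}\quad\zeta(p\cdot g,p')=\delta z. \]

\begin{lemma}\label{position}
Suppose that all periods exceed $2r$. For small $\delta$, each pair $(p,p')$ has at most one relative position in $B(r)$. Denote it by $\Delta(p,p')$. The set of pairs for which it exists and lies in the interior of $B(r)$ is open, and $\Delta$ is continuous there. For $g\in G$,
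\begin{equation}\label{equivariance}
\Delta(p\cdot g,p')=g^{-1}\Delta(p,p')
\end{equation}
whenever the right side lies in $B(r)$.

If $\Delta(p,p')$ and $\Delta(p',p'')$ lie in $B(r/3)$, then $\Delta(p,p'')$ and $\Delta(p',p)$ exist. Their distances to $\Delta(p,p')\Delta(p',p'')$ and to $\Delta(p,p')^{-1}$, respectively, tend uniformly to $0$ with $\delta$.
\end{lemma}

\begin{proof}
By (i) and compactness, a position $gz\in B(r)$ forces the stable distance from $p\cdot g$ to $p'$ to tend to $0$ with $\delta$. Suppose that $g_1z_1$ and $g_2z_2$ are two such positions. The orbit maps are injective on $\{|\log y|\le r\}$, so by compactness $g_1$ is close to $g_2$. The local product structure then gives $g_1=g_2$, and therefore $z_1=z_2$. It also gives openness and continuity. Formula \eqref{equivariance} follows from the definition.

Let $\Delta(p,p')=g_1z_1$ and $\Delta(p',p'')=g_2z_2$. By holonomy there is $g_2'$ close to $g_2$ with $p''\in\Ws(p\cdot g_1g_2')$. By (i) and (ii),
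\[ \zeta(p\cdot g_1g_2',p'')=\delta(y_2^\gamma z_1+z_2)+o(\delta). \]
This is the product law of $S$. The statement about inverses follows by applying it to the triple $p',\ p\cdot g_1,\ p$.
\end{proof}

\section{A homogeneous quadratic equation}\label{model}

\subsection{The equation in frequency variables}
Choose a smooth function $\kappa\ge0$ with compact support in $(0,1)$ such that
\[ \kappa(\rho)=\kappa(1-\rho),\qquad\int_0^1\kappa=1,\qquad\int_0^1|\kappa-1|<\tfrac1{10}. \]
Let $\Gamma_\sigma$ be the centred Gaussian probability on $\R^m$ with covariance $\sigma^2I$. For $\xi>0$ and $0<\rho<1$, put
\[ \sigma=\xi^\gamma,\quad\sigma_1=(\rho\xi)^\gamma,\quad\sigma_2=((1-\rho)\xi)^\gamma,\quad\theta_1=\frac{\sigma_2^2}{\sigma_1^2+\sigma_2^2},\quad\theta_2=1-\theta_1, \]
\[ \sigma_+^2=\sigma^2+\sigma_1^2+\sigma_2^2,\qquad\sigma_-^2=\sigma^2-\theta_1^2\sigma_1^2-\theta_2^2\sigma_2^2>0. \]
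Define a bilinear operation $P_{\xi,\rho}$ on finite measures on $\R^m$ by
\[ P_{\xi,\rho}(\delta_{z_1},\delta_{z_2})=(\sigma_+/\sigma)^m\,e^{-|z_1-z_2|^2/2\sigma^2}\;\Gamma_{\sigma_-}(\,\cdot-\theta_1z_1-\theta_2z_2). \]
If $Z_1,Z_2$ are independent Gaussian vectors with covariances $\sigma_1^2I$ and $\sigma_2^2I$, then $Z_1-Z_2$ is independent of $\theta_1Z_1+\theta_2Z_2$. Therefore, for $b\in\R^m$,
\begin{equation}\label{gauss}
P_{\xi,\rho}\big(\Gamma_{\sigma_1}(\,\cdot-b),\Gamma_{\sigma_2}\big)=e^{-|b|^2/2\sigma_+^2}\;\Gamma_\sigma(\,\cdot-\theta_1b).
\end{equation}
For measure-valued functions $U,V$ of $\xi>0$, set
\[ \cB(U,V)(\xi)=i\xi\int_0^1\kappa(\rho)\,P_{\xi,\rho}\big(U(\rho\xi),V((1-\rho)\xi)\big)\,d\rho. \]
This is symmetric in $U$ and $V$. By \eqref{gauss} with $b=0$, the functions $U_\tau(\xi)=e^{i\xi\tau}\Gamma_{\xi^\gamma}$ satisfy
\begin{equation}\label{freq}
\partial_\tau U_\tau=\cB(U_\tau,U_\tau),\qquad\tau\in\HH.
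\end{equation}

For a multi-index $\alpha$, put $\Gamma^\alpha(\xi)=\xi^{\gamma|\alpha|}\partial^\alpha\Gamma_{\xi^\gamma}$. Differentiating \eqref{gauss} at $b=0$ gives
\begin{equation}\label{triangular}
P_{\xi,\rho}\big(\Gamma^\alpha(\rho\xi),\Gamma_{\sigma_2}\big)=(\rho^\gamma\theta_1)^{|\alpha|}\,\Gamma^\alpha(\xi)+\cdots,
\end{equation}
where the dots stand for a combination of the $\Gamma^{\alpha'}(\xi)$ with $|\alpha'|<|\alpha|$. Note that $\theta_1$ depends only on $\rho$. We put
\[ \kappa_n(\rho)=2\kappa(\rho)(\rho^\gamma\theta_1)^n,\qquad M_n(s)=\int_0^1\kappa_n(\rho)\rho^s\,d\rho. \]

\begin{lemma}\label{mellin}
The only solution of $M_n(s)=1$ with $n\ge0$ and $\re s\ge0$ is $n=0$, $s=1$. It is a simple root.
\end{lemma}

\begin{proof}
For $n\ge1$ we have $|M_n(s)|<2\int\kappa\theta_1=1$, by the symmetry $\rho\leftrightarrow1-\rho$. The same symmetry gives $M_0(1)=1$. On $\{\re s\ge0\}$, the function $M_0(s)-1$ differs from $(1-s)/(1+s)$ by less than $1/5$. The latter has modulus at least $1/5$ when $|s-1|\ge1/2$. Rouch\'e's theorem finishes the proof.
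\end{proof}

\subsection{The equation on the group}
Let $L^1$ be the space of absolutely continuous complex measures on $S$, with the total variation norm. Let $L_g$ be left translation by $g$. Choose a real function $\psi\in C_c^\infty(0,\infty)$ with $\int\psi(y)^2dy/y=1$. For a finite measure $\mu$ on $S$, and for a function $U$ with values in $L^1(\R^m)$, define
\begin{align*}
\widehat\mu(\xi)&=\int_S y\,\psi(y\xi)\,e^{i\xi x}\,\delta_z\;d\mu(x,y,z),\\
AU&=\frac1{2\pi}\Big(\int_0^\infty\psi(y\xi)\,e^{-i\xi x}\,U(\xi)(z)\,d\xi\Big)\frac{dx\,dy\,dz}{y^2}.
\end{align*}
Then
\begin{equation}\label{hat}
\|\widehat\mu(\xi)\|\le C\|\mu\|/\xi,\qquad\widehat{L_g\mu}(\xi)=y\,e^{i\xi x}\,g_*\widehat\mu(y\xi),
\end{equation}
where $g_*$ refers to the action of $g$ on $\R^m$. A change of variables shows that $A$ intertwines the same two actions of $S$.

If $U$ is $C^2$ with support in a given compact interval, two integrations by parts give $\|AU\|\le C\|U\|_{C^2}$, and Fourier inversion gives $\widehat{AU}=U$. The same computation applies to $U_\tau$. The mass of $AU_\tau$ with respect to $dy/y$ is $O(1/y)$ as $y\to\infty$, and is exponentially small as $y\to0$. So
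\[ c(\tau)=AU_\tau \]
is a holomorphic map from $\HH$ to $L^1$, with $\widehat{c(\tau)}=U_\tau$ and
\begin{equation}\label{homog}
L_g\,c(\tau)=y\,c(g\tau),\qquad g=(x,y)\in G.
\end{equation}
We abbreviate $c=c(i)$ and $c'=c'(i)$. These two vectors are linearly independent.

Define $\cQ(\mu,\nu)=A\cB(\widehat\mu,\widehat\nu)$. By \eqref{freq},
\[ c'(\tau)=\cQ(c(\tau),c(\tau)). \]

\begin{lemma}\label{kernel}
There is a continuous symmetric function $q$ on $S\times S$ such that
\[ \cQ(\mu,\nu)=\Big(\iint q(g^{-1}g_1,g^{-1}g_2)\,d\mu(g_1)\,d\nu(g_2)\Big)dg. \]
It has compact support in $(y_1,y_2)$ and decreases rapidly in $(x_1,x_2,z_1,z_2)$.
\end{lemma}

\begin{proof}
By equivariance, $q(g_1,g_2)$ is the density of $\cQ(\delta_{g_1},\delta_{g_2})$ at the identity. In the variables $\xi_1=\rho\xi$ and $\xi_2=(1-\rho)\xi$, it equals
\[ \frac{y_1y_2}{2\pi}\iint\psi(\xi)\kappa(\rho)\psi(y_1\xi_1)\psi(y_2\xi_2)\,P_{\xi,\rho}(\delta_{z_1},\delta_{z_2})(0)\,e^{i(\xi_1x_1+\xi_2x_2)}\,d\xi_1d\xi_2. \]
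The factor $\psi(\xi)\kappa(\rho)$ confines $\xi_1,\xi_2$, and hence $y_1,y_2$, to a compact subset of $(0,\infty)$. The amplitude is smooth. Together with its derivatives it has Gaussian decay in $(z_1,z_2)$. Integration by parts gives the decay in $(x_1,x_2)$.
\end{proof}

It follows that $\|\cQ(\mu,\nu)\|\le\|q\|_*\|\mu\|\|\nu\|$, where
\[ \|q\|_*=\int_S\sup_{g_2}|q(g^{-1},g_2)|\,dg<\infty. \]
Moreover $\cQ(\delta_{g_1},\delta_{g_2})\in L^1$ is uniformly continuous in $(g_1,g_2)$, and tends to $0$ as the distance from $g_1$ to $g_2$ tends to infinity. Thus $g\mapsto\cQ(c(\tau),\delta_g)$ is continuous and vanishes at infinity. In particular, $\cQ(c(\tau),\cdot)$ is a compact operator.

\subsection{Stability}
For $f\in L^1$, let $f(\tau)$ be the solution of the linearized equation
\begin{equation}\label{linear}
f'(\tau)=2\cQ(c(\tau),f(\tau)),\qquad f(i)=f.
\end{equation}
Put $R(t)f=e^{-t}L_{a_t}^{-1}f(ie^{-t})$ for $t\geq 0$. By \eqref{homog}, $R$ is the strongly continuous semigroup obtained by adding the compact operator $-2i\cQ(c,\cdot)$ to the generator of $e^{-t}L_{a_t}^{-1}$. The solutions $c'(\tau)$ and $c(\tau)+\tau c'(\tau)$ of \eqref{linear} give
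\[ R(t)c'=e^tc',\qquad R(t)(c+ic')=c+ic'. \]

\begin{proposition}\label{stability}
The norm of $R(t)$ on $L^1/\langle c,c'\rangle$ tends to $0$ as $t\to\infty$.
\end{proposition}

\begin{proof}
The operator $R(t)$ differs by a compact operator from one of norm $e^{-t}$. By the theory of quasi-compact semigroups \cite[\S V.3]{EN}, we have an invariant decomposition $L^1=F\oplus F'$ with the following properties. The space $F$ is finite-dimensional and is the sum of the generalized eigenspaces of the generator for the eigenvalues $s$ with $\re s\ge0$. On $F'$ the norm of $R(t)$ tends to $0$. We must show that $F=\langle c,c'\rangle$.

For $n\ge-1$, let $\cE_n$ be the space of $f\in L^1$ such that, for every $\xi$, $\widehat f(\xi)$ is a combination of the $\Gamma^\alpha(\xi)$ with $|\alpha|\le n$. It is closed, and it is invariant under $R$ by \eqref{triangular} and \eqref{hat}. On $\cE_{-1}=\{\widehat f=0\}$ we have $\|R(t)\|\le e^{-t}$, so $F\cap\cE_{-1}=0$.

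\medskip
\textbf{Fact I.} \emph{The space $F$ is contained in some $\cE_n$.}
\medskip

The spectral projection onto $F$ preserves closed invariant subspaces. So it suffices to show that $\bigcup\cE_n$ is dense. Let $f$ be smooth with compact support. Since $f-A\widehat f\in\cE_{-1}$, it is enough to approximate $\widehat f$ by finite sums $\sum v_\alpha(\xi)\Gamma^\alpha(\xi)$, in the $C^2$ norm and with supports in a fixed interval.

First approximate $\widehat f$ by sums of products $v(\xi)\phi(z)$, where the Fourier transform of $\phi$ is smooth with compact support. Dividing Fourier transforms, write $\phi=\Gamma_{\xi^\gamma}*\phi_\xi$, with $\phi_\xi\in L^1(\R^m)$ smooth in $\xi$. Approximating $v(\xi)\phi_\xi$ by sums of products again, we are reduced to functions $v(\xi)\,\Gamma_{\xi^\gamma}*\phi$. Riemann sums reduce these to $v(\xi)\Gamma_{\xi^\gamma}(\,\cdot-b)$. The Taylor series in $b$ of such a function converges and has the required form. Fact I is proved.

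\medskip
Let $f\in\cE_n\setminus\cE_{n-1}$ be an eigenvector, with $R(t)f=e^{st}f$ and $\re s\ge0$. Choose $\alpha$ with $|\alpha|=n$ such that the coefficient of $\Gamma^\alpha(\xi)$ in $\widehat f(\xi)$ is not identically zero. Write this coefficient as $e^{-\xi}w(\xi)$. By \eqref{hat},
\begin{equation}\label{bound}
e^{-\xi}w(\xi)=O(1/\xi)\quad\text{on }(0,\infty).
\end{equation}
The same coefficient for $f(iy)$ is $y^{-s}e^{-y\xi}w(y\xi)$. So $w$ is $C^1$, and \eqref{linear} and \eqref{triangular} give
\begin{equation}\label{ode}
\mathcal D_sw:=\xi w'(\xi)-sw(\xi)-\xi\Big(w(\xi)-\int_0^1\kappa_n(\rho)w(\rho\xi)\,d\rho\Big)=0.
\end{equation}

\medskip
\textbf{Fact II.} \emph{Every solution of \eqref{ode} that is $O(1/\xi)$ at $0$ is a multiple of}
\[ w_s(\xi)=\sum_{j\ge0}p_j(s)\frac{\xi^{s+j}}{j!},\qquad p_j(s)=\prod_{l=0}^{j-1}\big(1-M_n(s+l)\big). \]

The series is a solution, by substitution. If a solution $w$ is $O(\xi^b)$ at $0$, then $(\xi^{-s}w)'=O(\xi^{b-\re s})$. Start with some $b<-1$ such that $b-\re s\notin\Z$. Each integration improves the exponent by $1$, until we find that $\xi^{-s}w$ has a limit at $0$. Subtracting a multiple of $w_s$, we may assume that this limit is $0$. Near $0$, the function $W(\xi)=\sup_{\xi'\le\xi}|\xi'^{-s}w(\xi')|$ is then finite. On every bounded interval it satisfies $W(\xi)\le C\int_0^\xi W$. So it vanishes, and Fact II is proved.

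\medskip
Since $\kappa$ vanishes near $1$, the numbers $M_n(s+l)$ decay exponentially in $l$. So $p_j(s)$ converges locally uniformly to a limit $p_\infty(s)$, which vanishes only if one of its factors does. We obtain
\[ \xi^{-s}e^{-\xi}w_s(\xi)\longrightarrow p_\infty(s)\qquad(\xi\to\infty). \]
By \eqref{bound}, $p_\infty(s)=0$. Lemma~\ref{mellin} then gives $n=0$ and $s\in\{0,1\}$. By Fact II, and because $F\cap\cE_{-1}=0$, both eigenspaces are lines.

It remains to exclude a vector $\tilde f\in F$ with $R(t)\tilde f=e^{st}(\tilde f+tf)$, where $s\in\{0,1\}$ and $f$ is the eigenvector with $w=w_s$. If $\tilde f\in\cE_n\setminus\cE_{n-1}$ with $n\ge1$, its top coefficients would satisfy \eqref{bound} and \eqref{ode}, which is impossible. So $\tilde f\in\cE_0$, and its coefficient $e^{-\xi}\tilde w$ satisfies \eqref{bound} and $\mathcal D_s\tilde w=w_s$. By Fact II, $\tilde w-\partial_sw_s$ is a multiple of $w_s$. Now $p_j(s)=0$ for $j\ge2$, so $w_s$ is a polynomial and
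\[ \xi^{-s}e^{-\xi}\tilde w(\xi)\longrightarrow p_\infty'(s)\qquad(\xi\to\infty). \]
This limit is not zero, because exactly one factor of $p_\infty$ vanishes at $s$, and it does so simply. This contradicts \eqref{bound}.
\end{proof}

We now fix some constants, which depend only on $(m,\gamma)$. Choose two linear forms $\ell=(\ell^0,\ell^1)$ on measures, given by smooth compactly supported functions on $S$, with $\ell(c)=(1,0)$ and $\ell(c')=(0,1)$. Put $\pr f=f-\ell^0(f)c-\ell^1(f)c'$. For a finite measure $\mu$, define $E_\mu(\tau)\in L^1$ and $E^t_\mu\in L^1$ by
\[ E_\mu'(\tau)=2\cQ\big(c(\tau),\mu+E_\mu(\tau)\big),\quad E_\mu(i)=0,\qquad E_\mu^t=e^{-t}L_{a_t}^{-1}E_\mu(ie^{-t}). \]

\begin{corollary}\label{timeT}
There is $T>0$ such that, for every finite measure $\mu$,
\[ \|\pr E^T_\mu\|\le\tfrac1{20}\|\mu\|,\qquad\text{and}\qquad e^{-T}\big(1+\|\ell^0\|\|c\|+\|\ell^1\|\|c'\|\big)\le\tfrac1{20}. \]
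\end{corollary}

\begin{proof}
For $\mu\in L^1$ we have $E^t_\mu=R(t)\mu-e^{-t}L_{a_t}^{-1}\mu$, and Proposition~\ref{stability} applies. In general $E^T_\mu=\int E^T_{\delta_g}\,d\mu(g)$, with a continuous integrand. So the bound extends to Dirac masses, and then to all $\mu$.
\end{proof}

Put $a=a_T$, $G_1=\{|x|\le\frac12,\ |\log y|\le\frac12\}$ and $G_0=G_1\cup aG_1\cup G_1a$. Fix a compact convex neighbourhood $\Omega$ of $G_0\cdot i$ in $\HH$.

\section{Discretization}\label{discrete}

Let $\varepsilon>0$ be small. From now on, $o(1)$ denotes a quantity that tends to $0$ with $\varepsilon$, and $O(\cdot)$ involves constants independent of $\varepsilon$. Both are uniform in the attractor and in the points considered.

We make the following choices, in order. None of them involves the attractor.

\begin{itemize}
\item A continuous, symmetric, compactly supported kernel $q_0$ with $|q_0|\le|q|$ and $\|q-q_0\|_*\le\varepsilon$, obtained by cutting off $q$. Let $\cQ_0$ be the corresponding bilinear map.
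\item A radius $r_0\ge1/\varepsilon$ such that $q_0$ is supported in $B(r_0/10)^2$.
\item A closed ball $W\subset\R^m$ about $0$ such that $B(r_0)\subset GW$.
\item A radius $r$ such that $W\,B(10r_0)\,W\subset B(r/3)$.
\end{itemize}

Let $K$ be as in Theorem~\ref{main}, with all periods greater than $2r$. We take $0<\eta<\varepsilon$ small, and then $\delta$ small. These last two parameters may depend on $K$.

\subsection{The net}
Let $Y=K\times W$, and identify $K$ with $K\times\{0\}$. Extend relative positions to $Y$ by
\[ \Delta\big((p,w),(p',w')\big)=w^{-1}\Delta(p,p')\,w'. \]
By Lemma~\ref{position}, positions in $B(10r_0)$ can be multiplied and inverted with errors that tend to $0$ with $\delta$. For each $p\in K$, every element $gw$ of $B(r_0)$ is the position of a point of $Y$, namely $(p\cdot g,w)$. In the formulas below, a term containing an undefined position is zero.

Let $X\subset Y$ be a maximal set such that $\Delta(k,k')\notin B(\eta)$ for all distinct $k,k'\in X$. It is finite, since $Y$ is compact. For small $\delta$ and any $k_0\in Y$, the points $\Delta(k_0,k)$ that lie in $B(2r_0)$ are $\eta/2$-separated. If $k_0\in K$, they are also $2\eta$-dense in $B(r_0)$.

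Let $\chi:S\to[0,1]$ be continuous, equal to $1$ on $B(2\eta)$ and supported in $B(3\eta)$. For $k_0\in Y$ and $k\in X$, put
\[ \chi_{k_0,k}(g)=\frac{\chi(\Delta(k_0,k)^{-1}g)}{\max\big(1,\sum_{k'\in X}\chi(\Delta(k_0,k')^{-1}g)\big)},\qquad\omega(k)=\int_S\chi_{k,k}\,dg. \]
The sum $\sum_k\chi_{k_0,k}$ is at most $1$. It equals $1$ on $B(r_0)$ if $k_0\in K$. By separation, the number of nonzero terms at a point of $B(r_0+2)$ is bounded, and $\omega(k)$ is bounded below, independently of $\delta$. Lemma~\ref{position} therefore gives, for small $\delta$,
\begin{equation}\label{weights}
\Big|\int_S\chi_{k_0,k}\,dg-\omega(k)\Big|\le\varepsilon\,\omega(k)\quad\text{if }\Delta(k_0,k)\in B(r_0+1).
\end{equation}

\subsection{The vector field}
Give $\C^X$ the $\ell^1$ norm. Define a symmetric bilinear map on it by
\begin{equation}\label{field}
Q(u,v)(k)=\omega(k)\sum_{k_1,k_2\in X}q_0\big(\Delta(k,k_1),\Delta(k,k_2)\big)\,u(k_1)\,v(k_2).
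\end{equation}
For $p\in K$ we compare $\C^X$ with measures on $S$ by two maps of norm at most $1$:
\[ (J_pf)(k)=\int_{B(r_0)}\chi_{p,k}\,df,\qquad\pi_pu=\sum_{\Delta(p,k)\in B(r_0+1)}u(k)\,\delta_{\Delta(p,k)}. \]
The measure $\pi_pJ_pf$ is obtained from $f$ by discarding the mass outside $B(r_0)$ and moving the rest by at most $3\eta$. Hence
\begin{equation}\label{weak}
\int\Phi\,d(\pi_pJ_pf)=\int\Phi\,df+o(1)\|f\|
\end{equation}
uniformly for $\Phi$ in any fixed compact family of continuous functions vanishing at infinity, with values in a Banach space.

Put $c_p=J_pc$ and $\ell_p=\ell\circ\pi_p$. The vectors $J_pf$ and the forms $\ell_p$ depend continuously on $p$. By \eqref{equivariance}, for small $\varepsilon$ and $g\in G_0$,
\begin{equation}\label{move}
\ell_{p\cdot g}=\ell\circ L_g^{-1}\circ\pi_p,\qquad c_{p\cdot g}=J_pL_gc+o(1).
\end{equation}

\begin{lemma}\label{compare}
If $\eta$ and then $\delta$ are small enough, then $\|Q\|=O(1)$, and
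\[ Q(J_pc(\tau),v)=J_p\cQ(c(\tau),\pi_pv)+o(1)\|v\| \]
for all $p\in K$, $\tau\in\Omega$ and $v\in\C^X$.
\end{lemma}

\begin{proof}
Let $q_0^*(g)=\sup_{g_2}|q_0(g^{-1},g_2)|$, a continuous function with compact support. Write $[k]$ for the basis vectors of $\C^X$. By Lemma~\ref{position}, up to an error that tends to $0$ with $\delta$,
\[ \|Q([k_1],[k_2])\|\le\sum_k\omega(k)\,q_0^*(\Delta(k_1,k)). \]
By \eqref{weights} with $k_0=k_1$, this is at most $\|q\|_*+1$ for small $\varepsilon$ and $\eta$.

Now suppose that $g_1=\Delta(p,k_1)\in B(r_0/2)$. We claim that
\[ Q([k_1],[k_2])=J_p\cQ_0(\pi_p[k_1],\pi_p[k_2])+o(1). \]
Because of the support of $q_0$, the $k$-th coordinates of both sides vanish unless $g_2=\Delta(p,k_2)$ and $g_k=\Delta(p,k)$ exist and lie in $B(r_0-1)$. In that case they are
\[ \omega(k)\,q_0\big(\Delta(k,k_1),\Delta(k,k_2)\big)\quad\text{and}\quad\int\chi_{p,k}(g)\,q_0(g^{-1}g_1,g^{-1}g_2)\,dg. \]
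Here $\Delta(k,k_j)$ is close to $g_k^{-1}g_j$, and $g$ is within $3\eta$ of $g_k$. The claim follows from \eqref{weights} and the uniform continuity of $q_0$.

The vector $J_pc(\tau)$ has mass $o(1)$ outside the set of such $k_1$. So
\[ Q(J_pc(\tau),v)=J_p\cQ(\pi_pJ_pc(\tau),\pi_pv)+o(1)\|v\|. \]
Finally, $\cQ(\delta_{g_1},\delta_{g_2})$ is bounded and uniformly continuous, so we may replace $\pi_pJ_pc(\tau)$ by $c(\tau)$.
\end{proof}

Lemma~\ref{compare} remains true if $Q$ is replaced by any symmetric bilinear map within $\varepsilon$ of it. In the next section, $Q$ denotes any of these maps. The fields $u\mapsto Q(u,u)$ form the open set of Theorem~\ref{main}, with $N+1=\#X$.

\section{From approximate leaves to leaves}\label{shadowing}

For $u\in\C^X$, let $u(\tau)$ be the solution of $u'(\tau)=Q(u(\tau),u(\tau))$ with $u(i)=u$.

\begin{lemma}\label{flow}
If $\|v\|$ and $\varepsilon$ are small, the solution with initial value $u=c_p+v$ is defined on $\Omega$, and
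\begin{equation}\label{approx}
u(\tau)=v+J_p\big(c(\tau)+E_{\pi_pv}(\tau)\big)+O(\|v\|^2)+o(1).
\end{equation}
\end{lemma}

\begin{proof}
The function $v+J_p(c(\tau)+E_{\pi_pv}(\tau))$ is bounded on $\Omega$ and has the right initial value. Apply Lemma~\ref{compare}, and \eqref{weak} with $\Phi(g)=\cQ(c(\tau),\delta_g)$. They show that this function satisfies the equation up to $O(\|v\|^2)+o(1)$. Since $\|Q\|=O(1)$, Gronwall's inequality on the segments issuing from $i$ gives the result.
\end{proof}

\subsection{Holonomy}
By \eqref{weak}, the values of $\ell_p$ on $J_pc$ and $J_pc'$ are $(1,0)+o(1)$ and $(0,1)+o(1)$. So a unique combination $b_p$ of these two vectors satisfies $\ell_p(b_p)=(1,0)$. It is continuous in $p$, and $b_p=c_p+o(1)$. Define the transversals
\[ \Sigma_p(\beta)=\{u\in\C^X:\ \ell_p(u)=(1,0),\ \|u-b_p\|<\beta\}. \]

Let $g\in G_0$. By \eqref{homog}, the function $\tau\mapsto\ell^1(L_g^{-1}c(\tau))$ has a simple zero at $g\cdot i$. It has no other zero in a closed disc of some fixed radius about that point. Let $u=c_p+v\in\Sigma_p(\beta)$, with $\beta$ and $\varepsilon$ small. By \eqref{weak}, \eqref{move} and \eqref{approx}, the function $\ell^1_{p\cdot g}(u(\tau))$ has exactly one zero $\tau(g)$ in the same disc, and $\tau(g)=g\cdot i+O(\|v\|)+o(1)$. Put
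\[ H_g(u)=u(\tau(g))\big/\ell^0_{p\cdot g}\big(u(\tau(g))\big). \]
This is holomorphic in $u$ and continuous in $(p,g,u)$. It satisfies $\ell_{p\cdot g}(H_gu)=(1,0)$ and
\begin{equation}\label{rough}
H_g(u)=c_{p\cdot g}+O(\|v\|)+o(1).
\end{equation}
The solution with initial value $\lambda u(\tau_0)$ is $\lambda u(\tau_0+\lambda(\tau-i))$. Uniqueness of the zero therefore gives
\begin{equation}\label{compose}
H_{g'}(H_gu)=H_{gg'}(u)\quad\text{if }g,g',gg'\in G_0\text{ and }v=o(1).
\end{equation}

\begin{lemma}\label{contract}
There is $\beta>0$ such that, for small $\varepsilon$, the map $H_a$ sends $\Sigma_p(\beta/2)$ into $\Sigma_{p\cdot a}(\beta/5)$ and is $\frac12$-Lipschitz there.
\end{lemma}

\begin{proof}
We have $H_a(u)=\lambda u(\tau)$, where $(\lambda,\tau)=(e^{-T},ie^{-T})+O(\|v\|)+o(1)$. Write $E=E^T_{\pi_pv}$. By \eqref{approx}, \eqref{homog} and Taylor's formula, there are small numbers $\lambda_0,\lambda_1$ such that
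\[ H_a(u)=e^{-T}v+J_pL_a\big(c+\lambda_0c+\lambda_1c'+E\big)+O(\|v\|^2)+o(1). \]
Applying $\ell_{p\cdot a}$, we find
\[ (\lambda_0,\lambda_1)=-\ell(E)-e^{-T}\ell(L_a^{-1}\pi_pv)+O(\|v\|^2)+o(1). \]
Corollary~\ref{timeT} and \eqref{move} now give
\[ \|H_a(u)-c_{p\cdot a}\|\le\tfrac1{10}\|v\|+O(\|v\|^2)+o(1). \]
Fix $\beta$ small, and then take $\varepsilon$ small. Then $H_a$ maps $\Sigma_p(\beta)$ into $\Sigma_{p\cdot a}(\beta/5)$. By Cauchy's inequality its derivative has norm at most $2/5$ on $\Sigma_p(\beta/2)$.
\end{proof}

\subsection{Proof of Theorem~\ref{main}}
By Lemma~\ref{contract} and \eqref{rough}, the limit
\[ \Psi(p)=\lim_{n\to\infty}H_a^n\big(b_{p\cdot a^{-n}}\big) \]
exists uniformly in $p$. The map $\Psi:K\to\C^X$ is continuous, $\Psi(p)=c_p+o(1)$, and $H_a\Psi(p)=\Psi(p\cdot a)$. Moreover, if $u_n\in\Sigma_{p\cdot a^{-n}}(\beta/2)$ and $H_au_n=u_{n-1}$ for all $n\geq1$, then $u_0=\Psi(p)$.

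Let $u_p(\tau)$ be the solution with initial value $\Psi(p)$. Let $[\Psi]:K\to\C P^N$ be the projectivization of $\Psi$.

\medskip
\textbf{Fact I.} \emph{The image of $[\Psi]$ contains no singular point, and $[\Psi]$ maps each leaf of $K$ onto a leaf of the foliation.}
\medskip

We have $\ell_p(u_p(i))=(1,0)$ and $\ell_p(u_p'(i))=(0,1)+o(1)$. So the vector field is not radial at $\Psi(p)$, which is the first assertion.

Let $g=(x,y)\in G_1$ and $g_n=a^nga^{-n}=(e^{-nT}x,y)\in G_1$. Put $u_n=H_{g_n}\Psi(p\cdot a^{-n})$. By \eqref{rough}, $u_n$ lies in $\Sigma_{p\cdot ga^{-n}}(\beta/2)$. Since $g_na=ag_{n-1}$, formula \eqref{compose} gives $H_au_n=u_{n-1}$. Hence $\Psi(p\cdot g)=H_g\Psi(p)$, that is,
\[ [\Psi(p\cdot g)]=[u_p(\tau(g))],\qquad g\in G_1. \]
The number $\tau(g)$ is defined by the equation $\ell^1(L_g^{-1}\pi_pu_p(\tau))=0$. Since $\ell$ is smooth, \eqref{weak} and \eqref{approx} show that the left side is $C^1$-close to $\ell^1(L_g^{-1}c(\tau))$ as a function of $(g,\tau)$. So $g\mapsto\tau(g)$ is $C^1$-close to $g\mapsto g\cdot i$. It is therefore injective on $G_1$, and its image contains the disc $|\tau-i|<1/4$.

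Thus the image of a leaf of $K$ lies in one leaf of the foliation, and contains a disc of uniform size about each of its points. It is open and closed in that leaf, so it is the whole leaf. Fact I is proved.

\medskip
\textbf{Fact II.} \emph{For small $\varepsilon$, the map $[\Psi]$ is injective.}
\medskip

Suppose that $\Psi(p')=\lambda\Psi(p)$. Then $c_{p'}=\lambda c_p+o(1)$. Both $c_p$ and $c_{p'}$ have norm $\|c\|+o(1)$, so $|\lambda|=1+o(1)$. There is a fixed ball of $S$ that carries nine tenths of the mass of $c$. Hence some $k\in X$ has its positions relative to both $p$ and $p'$ in a fixed ball. By Lemma~\ref{position}, $\Delta(p,p')$ exists and is bounded independently of $\varepsilon$.

Consider a sequence of such configurations with $\varepsilon\to0$, along which $\Delta(p,p')\to g_\infty$ and $\lambda\to\lambda_\infty$. The measures $\pi_pc_p$ and $\pi_pc_{p'}$ converge weakly to $c$ and $L_{g_\infty}c$. So $L_{g_\infty}c=\lambda_\infty c$. The stabilizer of the finite measure $|c|$ is a compact subgroup of $S$, hence trivial. We conclude that, for all such pairs, $\Delta(p,p')$ is within $o(1)$ of the identity and $\lambda=1+o(1)$.

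Write $\Delta(p,p')=gz$, and let $g_1=(0,e^{1/10})$. We have $u_{p'}(\tau)=\lambda u_p(i+\lambda(\tau-i))$. So the proof of Fact I provides $g_1'=g_1+o(1)$ such that $p\cdot g_1$ and $p'\cdot g_1'$ again have the same image under $[\Psi]$. By Definition~\ref{coordinate}(ii), the transverse component $z_1$ of their relative position satisfies
\[ |z_1|\ge\big(e^{\gamma/10}-o(1)\big)|z|. \]
But the supremum of $|z|$ over all pairs with the same image is finite. It must therefore be $0$. So $p'=p\cdot g$, with $g$ close to the identity.

It follows that $u_p(\tau(g))$ is proportional to $\Psi(p)$. Thus $\tau(g)$ is a zero of $\ell^1_p(u_p(\tau))$ close to $i$, and so $\tau(g)=i$. Hence $g$ is the identity and $p'=p$. Fact II is proved.

\medskip
Fix $\varepsilon$ small enough for all the above. This choice depends only on $(m,\gamma)$, and so does $\Pi(m,\gamma)=2r$. The map $[\Psi]$ is a homeomorphism onto a compact union of nonsingular leaves. These leaves are dense in it and noncompact, since this is true in $K$. This proves the first assertion of the theorem.

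For the second, let the finite group act diagonally on $Y=K\times W$. It preserves $\Delta$ up to the action of $O(m)$ on $S$. Since it acts freely on $K$, each of its orbits satisfies the separation condition defining $X$ when $\eta$ and $\delta$ are small. Take $X$ maximal among the invariant separated sets. It has the same density property as before. The group permutes the coordinates of $\C^X$ and preserves the field \eqref{field}. The points $b_p$, the maps $H_a$, and hence $\Psi$, are equivariant. \qed

\section{Anosov flows and solenoids}\label{examples}

\subsection{Anosov flows}
We use the following facts \cite{Mg,BM}. Let $\varphi_t$ be a smooth transitive Anosov flow of topological entropy $1$. Its strong unstable and strong stable manifolds carry continuous families of nonatomic measures of full support, which $\varphi_t$ multiplies by $e^t$ and $e^{-t}$ respectively. The holonomy along weak unstable leaves between two strong stable manifolds multiplies the stable measure by $e^{-t}$ at a point that it moves by time $t$ in the flow direction.

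\begin{theorem}\label{anosov}
Let $\varphi_t$ be a smooth transitive Anosov flow on a closed $3$-manifold $M$, with orientable stable and unstable bundles. For some $N$, there is a nonempty open set of degree two foliations by curves of $\C P^N$, each of which has an exceptional minimal set homeomorphic to $M$ by a map sending weak unstable leaves onto leaves.
\end{theorem}

\begin{proof}
We first lengthen the periods. Let $h_0>0$ be the entropy of the flow, and let $\Pi=\Pi(1,1)$. There are finitely many closed orbits of period at most $2\Pi/h_0$. There is also a compact invariant set $Z$, disjoint from them, of entropy greater than $h_0/2$. Indeed, in Bowen's finite-to-one Markov coding \cite{Bo}, it suffices to forbid one very long word from each code of these orbits, and this changes the entropy arbitrarily little.

Slow the flow down smoothly near these orbits, away from $Z$, until their periods exceed $2\Pi/h_0$. No period decreases, and the entropy remains greater than $h_0/2$. The new flow is a transitive Anosov flow with the same weak foliations. Rescale time by a constant so that its entropy is $1$. Now all periods exceed $\Pi$.

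For this new flow, let $h_x$ move points along the oriented strong unstable manifolds by Margulis measure $x$. Then $M$ is a normalized attractor. Let $\zeta(p,p')$ be the signed Margulis measure of the stable arc from $p$ to $p'$. Condition (i) of Definition~\ref{coordinate} is clear. The holonomy associated with $g=(x,y)$ moves the points of this arc by a time $-\log y+o(1)$ as $p'\to p$. This gives (ii) with $\gamma=1$. So $\zeta$ has type $(1,1)$, whatever time change was made, and Theorem~\ref{main} applies.
\end{proof}

\subsection{Solenoids}
Let $\Lambda$ be a topologically mixing hyperbolic attractor of a diffeomorphism $f$. Assume that its unstable manifolds are one-dimensional and carry a continuous orientation preserved by $f$. The suspension of $f^n$ is
\[ K_n=(\Lambda\times\R)\big/\big((p,t+n)\sim(f^np,t)\big). \]
With its weak unstable lamination, it is a cyclic cover of $K_1$ of degree $n$.

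\begin{theorem}\label{suspension}
There are $n$ and $N$ such that $K_n$ is realized by every foliation in a nonempty open set of degree two foliations by curves of $\C P^N$. The lamination $K_1$ is realized by a holomorphic foliation of a smooth projective variety.
\end{theorem}

\begin{proof}
Let $h_0$ be the entropy of $f$ on $\Lambda$. The unstable manifolds are the orbits of a continuous flow whose parameter $f$ multiplies by $e^{h_0}$ \cite{Mc}. So $K_n$, with the flow $\varphi_s(p,t)=(p,t+s/h_0)$, is a normalized attractor. Its periods are at least $nh_0$. We construct a transverse coordinate whose type does not depend on $n$.

Embed the ambient manifold in some $\R^d$. Let $\lambda<1$ be such that $f^j$ contracts local stable manifolds by a factor at most $C\lambda^j$ for $j\ge0$. Fix $\lambda<\vartheta<1$, and put $\vartheta_0=\max(\lambda/\vartheta,\vartheta)$. Let $D$ be a large integer, and let $(e_j)_{j\in\Z/D}$ be the standard basis of $\R^D$. For $p'$ in the stable manifold of $p$, set
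\[ \zeta\big((p,t),(p',t)\big)=\vartheta^t\sum_{j\in\Z}\vartheta^{-j}\,e_j\otimes(f^jp'-f^jp)\ \in\ \R^D\otimes\R^d. \]
If $D$ divides $n$, this is well defined on $K_n$. It is additive, and it is continuous on local stable pairs. The flow $\varphi_s$ multiplies it by $e^{-\gamma s}$, where $\gamma=-h_0^{-1}\log\vartheta$.

Let $p\ne p'$. Let $j_0$ be the last index at which the stable distance between $f^jp$ and $f^jp'$ is at least a small fixed constant. The term of index $j_0$ in the sum has norm at least $C^{-1}\vartheta^{-j_0}$. The term of index $j$ has norm at most
\begin{equation}\label{tails}
C\,\vartheta^{-j_0}\,\vartheta_0^{|j-j_0|}.
\end{equation}
Here $C$ does not depend on $D$. We fix $D$ so large that the term of index $j_0$ dominates the $e_{j_0}$-component of the sum. Then $|\zeta|$ is comparable to $\vartheta^{t-j_0}$, which proves (i).

For (ii) it remains to treat the holonomy along a bounded unstable arc, with $t$ bounded. As $p'\to p$ we have $j_0\to-\infty$. Backward iterates contract unstable arcs. So, when $|j-j_0|$ is bounded, the holonomy changes $f^jp'-f^jp$ by an amount tending uniformly to $0$. It changes $j_0$ by a bounded amount, so \eqref{tails} controls the other terms for both pairs. Hence it changes $\zeta$ by $o(|\zeta|)$.

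Thus $\zeta$ has type $(Dd,\gamma)$. Theorem~\ref{main} applies to $K_n$ as soon as $D$ divides $n$ and $nh_0>\Pi(Dd,\gamma)$.

The deck transformation $(p,t)\mapsto(f^{-1}p,t+1)$ commutes with $G$ and acts on $\zeta$ by the permutation $e_j\mapsto e_{j+1}$. By the second part of Theorem~\ref{main}, one of the foliations descends to the projective variety $\C P^N/(\Z/n)$. The group acts freely near the image of $K_n$. So the quotient is smooth near the image of $K_1$, and the foliation is nonsingular there. A resolution of singularities that is an isomorphism over the smooth locus gives the required variety.
\end{proof}

Sullivan's solenoid, the space $\mathcal S$ of orbits of $z\mapsto z^2$ in the punctured disc \cite{Su,D1}, is homeomorphic as a lamination to the suspension of Smale's dyadic solenoid attractor.

\begin{corollary}
Sullivan's solenoid is an exceptional minimal set of a holomorphic foliation by curves of a smooth projective variety.
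\end{corollary}

We close with two remarks on what is not proved here.

\begin{remark}
The dimension $N$ is the size of a very fine net, and we have no useful bound on it. The construction therefore says nothing about the plane, where the questions of \cite{CLS} and \cite{D1} are posed, nor about $\C P^3$. It prescribes the topological type of the lamination, but not the conformal structure of its leaves.
\end{remark}

\begin{remark}
We do not know whether every attractor of a flow with oriented one-dimensional strong unstable manifolds can be realized. For Anosov flows in dimension three, the stable Margulis measure gives a coordinate of type $(1,1)$ after any time change. For a general attractor, the type may deteriorate as the short periods are lengthened. The solenoids $\mathcal S_g$ of positive genus in \cite{D1} are also outside the scope of the method, since their leaves are not orbits of the affine group.
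\end{remark}

\end{document}
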